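\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\tb}{\mathit{tb}}
\newcommand{\mtb}{\mathit{mtb}}
\newcommand{\msl}{\mathit{msl}}

\begin{document}

\title[On the complexity of the Thurston--Bennequin invariant]{On the complexity of the maximal Thurston--Bennequin invariant, the arc index and the braid index of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We encode the independence number of a graph in the maximal Thurston--Bennequin invariant of a knot. As a consequence, the maximal Thurston--Bennequin invariant, the maximal self-linking number, the arc index and the braid index of a knot are NP-hard to compute, even approximately and even for knots of bounded genus.
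\end{abstract}

\maketitle

\section{Introduction}

A link in $\mathbb R^3$ is {\it Legendrian} if the form $dz-y\,dx$, whose kernel is the standard contact structure $\xi_0$, vanishes along it. An oriented Legendrian link $L$ has a linking number with its small vertical translate, the {\it Thurston--Bennequin invariant} $\tb(L)$. Bennequin \cite{Be} showed that it is bounded above on each topological type $k$. We write $\mtb(k)$ for the maximum, and call
\[
\delta(L)=\mtb(k)-\tb(L)
\]
the {\it defect} of a Legendrian link $L$ of type $k$.

Simple formulas for $\mtb$ are known for torus knots \cite{EH1}, alternating knots \cite{Ng} and $+$adequate knots \cite{Kal}. Torisu \cite{To} and Etnyre--Honda \cite{EH2} proved that
\begin{equation}\label{eq:sum}
\mtb(k_1\sharp k_2)=\mtb(k_1)+\mtb(k_2)+1.
\end{equation}
Dynnikov--Prasolov \cite{DP} proved that a minimal grid diagram realizes $\mtb$. Hence $\mtb$ is computable, and the {\it arc index} $a(k)$ satisfies
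\begin{equation}\label{eq:arc}
a(k)=-\mtb(k)-\mtb(\bar k),
\end{equation}
where $\bar k$ is the mirror image of $k$.

It is natural to look for an efficient rule which gives $\mtb$ for all knots. We show that there is none, unless $\mathrm P=\mathrm{NP}$. For a finite simple graph $G$, let $i(G)$ be the largest number of pairwise non-adjacent vertices.

\begin{theorem}\label{thm:graph}
From a graph $G$ one can construct, in polynomial time, a Legendrian knot $K_G$ with $\delta(K_G)=i(G)$.
\end{theorem}

This has consequences for invariants defined without contact geometry. Let $b(k)$ be the {\it braid index} of $k$, and let $\msl(k)$ be the maximal self-linking number of its transverse representatives.

\begin{theorem}\label{thm:hard}
Let a knot $k$ be given by a diagram with $c$ crossings.
\begin{enumerate}
\item Given also an integer $n$, it is NP-hard to decide each of the inequalities
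\[
\mtb(k)\geq n,\qquad \msl(k)\geq n,\qquad a(k)\leq n,\qquad b(k)\leq n.
\]
\item For every $\varepsilon>0$, it is NP-hard to estimate any of these four invariants with an error of at most $c^{1-\varepsilon}$.
\item For some $\varepsilon>0$, it is NP-hard to approximate $a(k)$ or $b(k)$ within the factor $1+\varepsilon$.
\end{enumerate}
Moreover, there is a constant $g_0$ such that all this remains true for knots of genus at most $g_0$.
\end{theorem}

In particular, unless $\mathrm{NP}=\mathrm{coNP}$, no upper bound for $\mtb$ and no lower bound for the braid index can be both sharp for all knots and certifiable in polynomial time. The genus behaves differently: deciding whether a classical knot has genus at most $n$ is in $\mathrm{NP}\cap\mathrm{coNP}$ (\cite{AHT}, \cite{La}).

We first encode $G$ in a link, for which the necessary upper bounds come from sublinks. The main difficulty is to keep these bounds when the components are joined into a knot. This is done by Proposition \ref{prop:tangle}, an analogue of \eqref{eq:sum} for a sphere which meets the link in four points.

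\begin{remark}
NP-hardness is known for the unlinking number (\cite{MRST}, \cite{KT}) and the crossing number \cite{MSS} of links with arbitrarily many components. As far as we know, it has not been shown before for any of the four invariants above, even for links. We do not claim that the problems in (1) belong to NP.

Several ingredients have precedents. Mohnke \cite{Mo} observed that the components of a link cannot always be made maximal at the same time. The two forms of a torus link in Step 1 of Section 2 are modelled on the copies and twisted copies of Dalton--Etnyre--Traynor \cite{DET}. Convex spheres with two and four punctures are used in \cite{To}, \cite{EH2} and \cite{ENV}. The idea of reading $\mtb(k)$ from doubles of $k$ goes back to Rudolph \cite{Rud}.
\end{remark}

\section{Fronts}

We describe Legendrian links and tangles by their {\it fronts}, that is, their projections to the $xz$-plane. At a crossing, the branch of smaller slope is the overpass. The crossing is positive exactly when both branches point to the left or both point to the right. The invariant $\tb$ is the writhe minus half the number of cusps.

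For a link $L$ with components $L_j$, put $t(L)=\sum_j\tb(L_j)$. The difference $\tb(L)-t(L)$ is twice the sum of the pairwise linking numbers, which is topological. So the defect may be computed with $t$ in place of $\tb$, and it does not depend on the orientation.

A {\it zigzag} is a pair of cusps at which a strand turns back and then forward again, rising or falling all the time. It lowers $\tb$ of its component by one. If its middle branch passes across a horizontal strand, the two strands form a negative braid crossing.

The {\it $n$-copy} of a front consists of $n$ close vertical translates. These are parallel with respect to the contact framing. A positive full twist of $n$ strands can be drawn without cusps. Inserting one in an $n$-copy raises the framing by one and does not change $\tb$ of any component.

We also write fronts as words, read from left to right, with strands numbered from the top. The letters $l_j$, $r_j$ and $\sigma_j$ denote a left cusp, a right cusp and a crossing in the positions $j$ and $j+1$. We need two tangles with four ends on the right:
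\[
\kappa=l_1l_3,\qquad
\tau=l_1l_3\,\sigma_2\,l_2\,\sigma_3\sigma_3\sigma_1\sigma_2\sigma_2\sigma_1\sigma_3\,r_2 .
\]
Thus $\kappa$ is a pair of left cusps, one above the other. The tangle $\tau$ has no closed component. It joins end $1$ to end $3$, and end $2$ to end $4$. Suppose that the cusps of $\kappa$ lie on different components of a link. Then replacing $\kappa$ by $\tau$ merges these components, and an orientation of the new link induces one of the old link.

For $d\geq0$ we define two tangles with $d+1$ strands running from left to right. The tangle $X_1$ is the $(d+1)$-copy of a strand with one zigzag. To obtain $X_0$, start with two horizontal strands. Keep the upper one straight, and let the lower one cross it twice, by a rising zigzag followed by a falling one. Then replace the second strand by its $d$-copy, and give these $d$ strands one positive full twist.

\begin{lemma}\label{lem:box}
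The tangles $X_0$ and $X_1$ are smoothly isotopic relative to their ends.
\end{lemma}

\begin{proof}
For $d=1$, both are the negative full twist of two strands. Relative to a straight strand, the contact framing of the second strand is $-2$ in $X_0$ and $-1$ in $X_1$. So, for any $d$, both tangles arise from this braid by replacing the second strand with $d$ parallels of framing $-1$.
\end{proof}

Now let $G=(V,E)$ be a non-empty graph. A {\it cover} is a set $S\subset V$ which contains an endpoint of every edge. The smallest size of a cover is $|V|-i(G)$. To each cover $S$ we associate a Legendrian link $L(S)$ and a Legendrian knot $K(S)$.

\smallskip
{\it Step 1.} For each $v\in V$, draw a front with two cusps and no crossing. Stack these fronts vertically, with left cusps in $\{x<0\}$ and right cusps in $\{x>0\}$. If $v$ has degree $d$, replace its front by the $(d+1)$-copy. Call the top component $U_v$, and call the others $A_{v,e}$, where $e$ runs over the edges at $v$. Choose a box in $\{x>0\}$ through which the $d+1$ upper strands pass. Fill it with $X_1$ if $v\in S$, and with $X_0$ otherwise. Then
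\[
(\tb(U_v),\tb(A_{v,e}))=
\begin{cases}(-2,-2)&\text{if }v\in S,\\ (-1,-3)&\text{if }v\notin S.\end{cases}
\]

{\it Step 2.} Stretch the rightmost cusps of all $A_{v,e}$ to the right into thin fingers. Reorder the fingers, in a way independent of $S$, so that for each edge $e=uv$ those of $A_{u,e}$ and $A_{v,e}$ become neighbours without crossing each other. We do this by insertion, starting from the bottom, so that each finger moves at most once, downward across some of the others. This is a Legendrian isotopy.

For each $e=uv$, insert a crossing between the lower strand of its upper finger and the upper strand of its lower finger. This joins $A_{u,e}$ and $A_{v,e}$ into a knot $C_e$. The new crossing is positive, so
\[
\tb(C_e)=\tb(A_{u,e})+\tb(A_{v,e})+1 .
\]
Note that the upper strands of $A_{u,e}$ and $A_{v,e}$, and hence both boxes, now lie on the same arc of $C_e\cap\{x>0\}$.

\smallskip
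{\it Step 3.} If both endpoints of $e$ are in $S$, add a small zigzag to $C_e$ in one of its boxes. Since $S$ is a cover, we now have $\tb(C_e)=-4$ for every $e$. Replace each $C_e$ by its $2$-copy $C_e\cup C_e'$. The result is $L(S)$, and
\begin{equation}\label{eq:t}
t(L(S))=-|V|-|S|-8|E| .
\end{equation}

{\it Step 4.} Every component of $L(S)$ has a left cusp in $\{x<0\}$. Stretch one such cusp of each component to the left, and replace the top two by $\tau$. Next stretch one of the two leftmost cusps of this $\tau$, together with the remaining chosen cusps, further to the left, and again replace the top two by $\tau$. Continue until one component is left. This is $K(S)$.

\smallskip
The set $V$ is itself a cover, and we define $K_G=K(V)$. Its front can be written down in polynomial time.

\begin{proposition}\label{prop:lower}
We have $\delta(K_G)\geq i(G)$.
\end{proposition}

\begin{proof}
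Let $S$ be a cover. Before the doubling in Step 3, the links made from $S$ and from $V$ are related by a smooth isotopy supported in the boxes, by Lemma \ref{lem:box}. This isotopy respects the contact framing of each $C_e$, because $\tb(C_e)=-4$ in both links. It moves only one arc of $C_e\cap\{x>0\}$, so it also respects the framing of that arc relative to its ends. Therefore $L(S)$ and $L(V)$ are related by a smooth isotopy supported in $\{x>0\}$.

Step 4 takes place in $\{x<0\}$ and does not depend on $S$. Hence $K(S)$ has the same knot type as $K_G$, and \eqref{eq:t} gives
\[
\tb(K(S))-\tb(K_G)=t(L(S))-t(L(V))=|V|-|S| .
\]
For a smallest cover, this equals $i(G)$.
\end{proof}

\section{Preliminaries from contact topology}

We regard $(\mathbb R^3,\xi_0)$ as the complement of a point in the tight $3$-sphere. We use the theory of convex surfaces freely; see \cite{Gi}, \cite{Ho}, \cite{EH1} and \cite[Section 1]{CGH}.

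We need two upper bounds for $\tb$. In the first one, $r$ denotes the rotation number.

\begin{theorem}[Bennequin \cite{Be}]\label{thm:ben}
If an oriented Legendrian link $L$ bounds a Seifert surface $F$, then $\tb(L)+|r(L)|\leq-\chi(F)$.
\end{theorem}

A {\it ruling} of a front (more precisely, an ungraded normal ruling) divides the strands on each generic vertical line into pairs. The pairing is constant between singular points, and it obeys two rules.
\begin{enumerate}
\item[(i)] The two branches of a cusp are paired, and the other pairs continue past the cusp.
\item[(ii)] The two branches of a crossing are not paired with each other. Either the pairing follows the strands through the crossing, or the crossing is a {\it switch}. At a switch the pairing of the positions does not change, and the two pairs involved must span nested or disjoint intervals.
\end{enumerate}
For a tangle, no condition is imposed at the ends.

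\begin{theorem}[Rutherford \cite{Rut}]\label{thm:ruling}
If the front of a Legendrian link $L$ has a ruling, then $L$ attains the Kauffman polynomial bound for $\tb$. In particular, $\delta(L)=0$.
\end{theorem}

Next we find a normal form for a ball whose boundary meets a Legendrian link in four points. Let $Q$ be the box $[-1,0]\times[-R,R]\times[-1,1]$ with rounded edges, where $R$ is large. Let $p_1,\dots,p_4$ be points of the $z$-axis in the face $\{x=0\}$, numbered from the top. Let $\ell$ be the union of the four Legendrian lines through them parallel to the $x$-axis. After a vertical compression, any front with four ends on the right gives a Legendrian tangle in $Q$ which ends along $\ell$.

The contact vector field $(x+\frac12)\partial_x+y\partial_y+2z\partial_z$ is transverse to $\partial Q$, so $\partial Q$ is convex. On the face $\{x=0\}$, the leaves of the characteristic foliation are the lines $z=\text{const}$, and the dividing curve is $y=4z$. Sliding it along the leaves, we obtain a dividing curve $\Gamma_0$ which contains the segment from $p_1$ to $p_4$.

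For a $3$-braid $W$, let $h_W$ be a diffeomorphism of $Q$, supported near the face $\{x=0\}$, which appends $W$ to the ends $1,2,3$ of every tangle. We call a positive word in $\sigma_1,\sigma_2$ {\it reduced} if it contains neither $\sigma_1\sigma_2\sigma_1$ nor $\sigma_2\sigma_1\sigma_2$.

Let $\Lambda$ be a Legendrian link in $S^3$. We call an orientation-preserving embedding $g:Q\to S^3$ {\it admissible} if $g(\partial Q)$ is transverse to $\Lambda$ and meets it exactly in $g(p_1),\dots,g(p_4)$.

\begin{lemma}\label{lem:ball}
Every admissible embedding $g$ is isotopic, through admissible embeddings, to $\varphi\circ h_W$, where $W$ is a reduced word and $\varphi$ is a contact embedding such that $\varphi^{-1}(\Lambda)$ agrees with $\ell$ near $\partial Q$.
\end{lemma}

Here $\varphi$ is allowed to reverse the coorientation of the contact planes.

\begin{proof}
Perturb $g$ so that $\Sigma=g(\partial Q)$ is convex with a generic characteristic foliation. By tightness, the dividing set $\Gamma$ is one circle, and all but finitely many leaves cross it. We may assume that the four points of $\Lambda\cap\Sigma$ lie on four different leaves which cross $\Gamma$. Sliding $\Gamma$ along the leaves, we make it pass through these points.

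Choose an orientation-preserving diffeomorphism of $\partial Q$ which permutes the $p_j$ and takes $g^{-1}(\Gamma)$ to $\Gamma_0$. After composing it with a rotation along $\Gamma_0$, we may assume that it fixes $p_4$. Relative to the four points, it is then isotopic to the restriction of $h_{W'}$ for a $3$-braid $W'$.

Put $\Delta=\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$. We can write $W'=W\Delta^n$ with $W$ reduced and $n\in\mathbb Z$. Indeed, a large power of the central element $\Delta^2$ makes $W'$ positive, and each subword $\Delta$ can then be moved to the right end by $\Delta\sigma_j=\sigma_{3-j}\Delta$. The map $h_\Delta$ preserves the segment from $p_1$ to $p_3$. A circle which contains this segment and passes through $p_4$ is unique up to isotopy relative to the four points, so $h_\Delta$ preserves $\Gamma_0$ up to such an isotopy. Thus, after an admissible isotopy, $\varphi=g\circ h_W^{-1}$ takes $\Gamma_0$ to $\Gamma$.

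It remains to make $\varphi$ a contact embedding. Take a contact vector field transverse to $\Sigma$, pointing outward, with dividing set $\Gamma$. Transversality depends only on the restriction of its Hamiltonian to $\Sigma$, and this restriction vanishes on $\Lambda\cap\Sigma$. So we may choose the Hamiltonian to vanish on $\Lambda$, and then the vector field is tangent to $\Lambda$. After the usual cut-off, its flow gives an $\mathbb R$-invariant neighbourhood $\Sigma\times\mathbb R$ in which $\Lambda$ consists of four vertical lines. Do the same for $\partial Q$, $\Gamma_0$ and $\ell$, and identify the two neighbourhoods by $\varphi|_{\partial Q}\times\mathrm{id}$.

The two contact structures are now given by forms $\lambda_j+u_j\,ds$ for $j=0,1$, where $s$ is the coordinate of $\mathbb R$. Both functions $u_j$ vanish transversely along the dividing curve and nowhere else. After multiplying one form by a nowhere vanishing function, we have $u_0=u_1=u$. The contact condition $u\,d\lambda+\lambda\wedge du>0$ is convex in $\lambda$, so the linear interpolation consists of contact forms. The four lines are Legendrian for all of them. Hence Gray's isotopy, which exists by $\mathbb R$-invariance, preserves these lines.

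So an admissible isotopy makes $\varphi$ a contact embedding near $\partial Q$ which takes $\ell$ to $\Lambda$. By Eliashberg \cite{El}, two tight contact structures on a ball which agree near the boundary are isotopic relative to the boundary. A last isotopy therefore makes $\varphi$ a contact embedding on all of $Q$.
\end{proof}

The following lemma compares our four invariants when the genus is small.

\begin{lemma}\label{lem:genus}
If $k$ is a knot of genus $g$, then
\[
\mtb(k)\leq\msl(k)\leq\mtb(k)+2g,\qquad a(k)-4g\leq 2b(k)\leq a(k).
\]
\end{lemma}

\begin{proof}
The number $\msl(k)$ is the maximum of $\tb+|r|$ over the Legendrian representatives of $k$ (see \cite{EH1}). A stabilization does not increase $\tb+|r|$. So, for the first assertion, it suffices to show that $|r(K)|\leq2g$ when $K$ does not destabilize. If $\tb(K)\geq-1$, this follows from Theorem \ref{thm:ben}.

If $\tb(K)\leq-2$, make a Seifert surface $F$ of genus $g$ convex. Its dividing set contains $-\tb(K)$ arcs and cuts $F$ into a positive part $F_+$ and a negative part $F_-$, and $r(K)=\chi(F_+)-\chi(F_-)$. For a component $Y$ of $F_\pm$ adjacent to $j$ dividing arcs, put $e(Y)=\chi(Y)-j/2$. No $Y$ is a disk with $j=0$, by tightness. No $Y$ is a disk with $j=1$, since a boundary-parallel dividing arc would give a destabilization \cite{EH1}. Thus $e(Y)\leq0$ for all $Y$. The sum of the $e(Y)$ is $\chi(F)$. Their sum with the signs of the regions is $r(K)$, because each arc has one side of each sign. Hence $|r(K)|\leq-\chi(F)<2g$.

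A closed $n$-braid of writhe $w$ has self-linking number $w-n$, and its mirror image has self-linking number $-w-n$. So $2b(k)\geq-\msl(k)-\msl(\bar k)\geq a(k)-4g$, by \eqref{eq:arc}. Finally, a grid diagram gives a closed braid with one strand for each horizontal edge pointing left, and another with one strand for each horizontal edge pointing right (\cite{Cr}, \cite{NT}). Therefore $2b(k)\leq a(k)$.
\end{proof}

\section{Proof of Theorem 1.1}

In view of Proposition \ref{prop:lower}, we have to bound $\delta(K_G)$ from above. We begin with the link.

\begin{lemma}\label{lem:link}
We have $\delta(L(V))\leq i(G)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be any Legendrian link of the same type as $L(V)$. We keep the names $U_v$, $C_e$, $C'_e$ for its components, and put
\[
\beta_v=-1-\tb(U_v),\qquad \gamma_e=-8-\tb(C_e)-\tb(C'_e).
\]
We apply Theorem \ref{thm:ben} to three kinds of sublinks. First, $U_v$ is unknotted, so $\beta_v\geq0$. Second, $C_e\cup C_e'$ bounds an annulus, and its linking number is $4$ for the boundary orientation. So $\gamma_e\geq0$.

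Third, let $e=uv$. In Step 1 for the cover $V$, the link $U_v\cup A_{v,e}$ is a $2$-copy of an unknot with $\tb=-2$. It bounds an annulus, and its linking number is $2$ for the boundary orientation. The same holds for $U_u\cup A_{u,e}$. The diagrams of these two links are disjoint, and Step 2 joins them by a single crossing. Hence $U_u\cup C_e\cup U_v$ has the type of their connected sum, which bounds a pair of pants. We obtain
\[
\tb(U_u)+\tb(C_e)+\tb(U_v)+2(2+2)\leq1 ,
\]
and likewise with $C_e'$ in place of $C_e$. So, if $\beta_u=\beta_v=0$, then $\tb(C_e)$ and $\tb(C'_e)$ are at most $-5$, and $\gamma_e\geq2$.

It follows that the vertices with $\beta_v>0$, together with one endpoint of each edge with $\gamma_e>0$, form a cover. Therefore $\sum\beta_v+\sum\gamma_e\geq|V|-i(G)$. By \eqref{eq:t},
\[
t(\Lambda)=-|V|-8|E|-\sum_v\beta_v-\sum_e\gamma_e\leq t(L(V))+i(G).\qedhere
\]
\end{proof}

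The tangle $\tau$ was chosen for the sake of the next lemma.

\begin{lemma}\label{lem:close}
For every reduced word $W$, the front $\tau W$ can be extended on the right to the front of a link of defect zero.
\end{lemma}

\begin{proof}
The table shows two rulings of $\tau$. Each row gives the pairing just after the indicated letters, and a star marks a switch.
\[
\begin{array}{c|l|l}
 &\text{first ruling}&\text{second ruling}\\ \hline
l_1l_3 & 12|34 & 12|34\\
\sigma_2 & 12|34\ * & 13|24\\
l_2 & 14|23|56 & 15|23|46\\
\sigma_3 & 14|23|56\ * & 15|23|46\ *\\
\sigma_3 & 14|23|56\ * & 15|24|36\\
\sigma_1 & 13|24|56 & 14|25|36\\
\sigma_2 & 12|34|56 & 14|26|35\\
\sigma_2 & 13|24|56 & 14|26|35\ *\\
\sigma_1 & 14|23|56 & 16|24|35\\
\sigma_3 & 14|23|56\ * & 16|23|45\\
r_2 & 12|34 & 14|23
\end{array}
\]
Put $P_0=13|24$, $P_1=14|23$ and $P_2=12|34$. For $j=1,2$, a crossing $\sigma_j$ which is not a switch interchanges $P_0$ and $P_j$, and $\sigma_j$ may be a switch when the pairing is $P_j$.

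Write $W$ as a product of maximal blocks $\sigma_j^n$. Since $W$ is reduced, $n\geq2$ in each block other than the first and the last. If the first block is $\sigma_j^n$, take the ruling of $\tau$ which ends in $P_j$, and switch at all crossings of this block except the last. We arrive at $P_0$. In each later block, switch at all crossings except the first and the last. If $n\geq2$, this leads from $P_0$ back to $P_0$. A last block with $n=1$ leads to $P_1$ or $P_2$. So $\tau W$ has a ruling, and this is also true if $W$ is empty.

According as the final pairing is $P_0$, $P_1$ or $P_2$, close the front by $\sigma_2r_1r_1$, $r_2r_1$ or $r_1r_1$. The ruling extends, and Theorem \ref{thm:ruling} applies.
\end{proof}

\begin{proposition}\label{prop:tangle}
Let $L$ be a Legendrian link whose front contains $\kappa$, with the two cusps on different components. Let $L'$ be obtained by replacing $\kappa$ with $\tau$. Then $\delta(L')\leq\delta(L)$.
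\end{proposition}

\begin{proof}
Orient $L'$, and give $L$ the induced orientation. We may assume that the replacement takes place in $Q$. Let $\Lambda$ be a Legendrian link of the same type as $L'$ with maximal $\tb$. An orientation-preserving diffeomorphism of $S^3$ taking $L'$ to $\Lambda$ restricts to an admissible embedding $g$ of $Q$. It has two properties: the tangle $g^{-1}(\Lambda)$ is isotopic to $\tau$ relative to its ends, and the link $(\Lambda-g(Q))\cup g(\kappa)$ has the type of $L$. Both persist under an isotopy through admissible embeddings.

Take $\varphi$ and $W$ from Lemma \ref{lem:ball}, and consider the Legendrian links
\[
\Lambda_\tau=(\Lambda-\varphi(Q))\cup\varphi(\tau W),\qquad
\Lambda_\kappa=(\Lambda-\varphi(Q))\cup\varphi(\kappa W).
\]
By the two properties, the Legendrian tangle $T=\varphi^{-1}(\Lambda)$ is smoothly isotopic to $\tau W$ relative to its ends, and $\Lambda_\kappa$ has the type of $L$.

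Compare the contact framings of $T$ and $\tau W$ by this isotopy, and let $n$ be the total amount by which the former exceeds the latter on the two arcs. In any Legendrian link containing $\tau W$, replacing it by $T$ preserves the link type and adds $n$ to $\tb$. Applying this to the link of Lemma \ref{lem:close}, we find $n\leq0$. Applying it to $\Lambda_\tau$, we get
\begin{equation}\label{eq:first}
\tb(\Lambda)\leq\tb(\Lambda_\tau).
\end{equation}

Next, when an oriented Legendrian tangle in a ball is replaced by another with the same oriented ends, the change of $\tb$ does not depend on the part outside the ball. To see this, cut the link and its push-off along the boundary sphere, and close up the pieces by disjoint arcs in the sphere. Cycles on opposite sides of a sphere do not link, so $\tb$ is the sum of an inner term and an outer term. Hence
\begin{equation}\label{eq:second}
\tb(\Lambda_\tau)-\tb(\Lambda_\kappa)=\tb(L')-\tb(L).
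\end{equation}
From \eqref{eq:first} and \eqref{eq:second},
\[
\delta(L')=\tb(\Lambda)-\tb(L')\leq\tb(\Lambda_\kappa)-\tb(L)\leq\delta(L).\qedhere
\]
\end{proof}

The knot $K_G$ is obtained from $L(V)$ by Legendrian isotopies and replacements as in Proposition \ref{prop:tangle}. By Lemma \ref{lem:link},
\[
\delta(K_G)\leq\delta(L(V))\leq i(G).
\]
Together with Proposition \ref{prop:lower}, this proves Theorem \ref{thm:graph}. \qed

\section{Proof of Theorem 1.2}

Formula \eqref{eq:arc} involves the mirror image, about which Theorem \ref{thm:graph} says nothing. We remove its influence, and bound the genus at the same time, by passing to a highly twisted double.

Take two horizontal strands and give each of them a falling zigzag. By a Legendrian isotopy, bring the two left cusps next to each other, and replace them by $\tau$. Call the resulting tangle $\rho$. The upper branch of each of these cusps leads to a left end. So $\rho$ joins the two left ends to each other, and the two right ends to each other.

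For an oriented knot $k$ and an integer $f$, take an annulus with core $k$ and framing $f$. In a small ball which meets the annulus in a rectangle, replace the two boundary strands by $\rho$. We obtain a knot $D(k,f)$. Outside the ball it is oriented as the boundary of the annulus.

\begin{lemma}\label{lem:double}
There are constants $g_0$ and $c_0$ with the following property. Suppose that $f\geq-\mtb(\bar k)$, and put $D=D(k,f)$ and $m=f-\mtb(k)$. Then $D$ has genus at most $g_0$, and each of the numbers
\[
-\mtb(D),\qquad-\msl(D),\qquad a(D),\qquad 2b(D)
\]
differs from $2m$ by at most $c_0$.
\end{lemma}

\begin{proof}
The annulus meets the boundary of the ball in two arcs. Together with $\rho$ they form a fixed oriented link, which bounds a fixed Seifert surface in the ball. Adding the part of the annulus outside the ball, we get a Seifert surface for $D$ of bounded genus.

By \eqref{eq:arc}, $m\geq a(k)>0$. Take the $2$-copy of a representative of $k$ with maximal $\tb$, and insert $m$ positive full twists. This Legendrian link represents the boundary of the annulus. Its defect is zero, since both components are maximal. For the boundary orientation it has $\tb=2\mtb(k)-2f=-2m$. After adding the two zigzags, the defect is $2$. After inserting $\tau$, it is at most $2$, by Proposition \ref{prop:tangle}. These operations change $\tb$ by a constant. Hence $\mtb(D)+2m$ is bounded independently of $k$ and $f$.

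Now take a Legendrian representative of $\bar k$ with $\tb=-f$. Its $2$-copy, with opposite orientations on the components, has $\tb=0$. Inserting a fixed front for the mirror image of $\rho$, we get a representative of $\bar D$ whose $\tb$ is a constant. On the other hand, $\mtb(\bar D)<2g_0$ by Theorem \ref{thm:ben}. So $\mtb(\bar D)$ is also bounded. The remaining assertions follow from \eqref{eq:arc} and Lemma \ref{lem:genus}.
\end{proof}

Let $G$ be a graph, and let $s$ be the total number of crossings and cusps of $K_G$. For $N\geq1$, place $N$ copies of $K_G$ side by side and join neighbouring cusps. This gives a front $K$ for their connected sum $k$. By \eqref{eq:sum} and Theorem \ref{thm:graph},
\[
\mtb(k)=\tb(K)+N\,i(G).
\]
Changing each crossing of $K$ at the cost of one zigzag, we get a front of $\bar k$. Let $-f$ be its Thurston--Bennequin invariant. Then $f\geq-\mtb(\bar k)$ and $|f|=O(Ns)$. So we can draw, in time polynomial in $N$ and $s$, a diagram of $D=D(k,f)$ with $c\leq c_1Ns$ crossings, where $c_1$ is a constant. The genus of $D$ is at most $g_0$. If $J$ is any of the four numbers in Lemma \ref{lem:double}, then
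\begin{equation}\label{eq:J}
\bigl|J-2\bigl(f-\tb(K)-N\,i(G)\bigr)\bigr|\leq c_0 .
\end{equation}
Here $f$ and $\tb(K)$ are read off from the fronts.

\smallskip
(1) Fix $N>c_0$. By \eqref{eq:J}, for any integer $j$ we have $i(G)\geq j$ if and only if
\[
J\leq2(f-\tb(K)-Nj)+c_0 .
\]
Deciding whether $i(G)\geq j$ is NP-complete \cite{Kar}, so (1) follows.

\smallskip
(2) We may assume $\varepsilon<1$. Choose $N$, bounded by a polynomial in $s$, such that $2(c_1Ns)^{1-\varepsilon}+c_0<N$. An estimate of one of the four invariants with error at most $c^{1-\varepsilon}$ gives $J$ with error at most $2c^{1-\varepsilon}$. By \eqref{eq:J}, it determines $i(G)$ with error less than $1/2$, and hence exactly.

\smallskip
(3) There is $\eta>0$ such that, for graphs with $n$ vertices of degree at most three, it is NP-hard to estimate $i(G)$ with error at most $\eta n$ \cite{BK}. Let $G$ be such a graph, and take $N=1$.

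The front $K_G$ has $O(n)$ cusps. Apart from the crossings made by reordering the fingers in Step 2, it has $O(n)$ crossings. After Step 3 a finger has four strands, two in each direction, so the reordering contributes nothing to the writhe. Thus $|\tb(K_G)|=O(n)$.

We now choose $f$ more economically. When a strand of a finger moves down across other fingers, all these crossings can be changed at once by a single falling zigzag. Each finger moves at most once. So $\bar k$ has a front with $O(n)$ cusps and writhe $O(n)$, and we may take $|f|=O(n)$.

By \eqref{eq:J}, both $a(D)$ and $b(D)$ are then $O(n)$. Approximating either within the factor $1+\varepsilon$ gives $i(G)$ with error $O(\varepsilon n)+c_0$. For small $\varepsilon$ and large $n$, this is less than $\eta n$.

\smallskip
All the knots $D$ used above have genus at most $g_0$, and so Theorem \ref{thm:hard} is proved. \qed

\bibliographystyle{amsplain}
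\begin{thebibliography}{99}

\bibitem{AHT} I. Agol, J. Hass and W. Thurston, {\it The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. {\bf 358} (2006), 3821--3850.

\bibitem{Be} D. Bennequin, {\it Entrelacements et \'equations de Pfaff}, Ast\'erisque {\bf 107--108} (1983), 87--161.

\bibitem{BK} P. Berman and M. Karpinski, {\it On some tighter inapproximability results}, Automata, Languages and Programming, Lecture Notes in Comput. Sci. {\bf 1644}, Springer, 1999, 200--209.

\bibitem{CGH} V. Colin, E. Giroux and K. Honda, {\it Finitude homotopique et isotopique des structures de contact tendues}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 109} (2009), 245--293.

\bibitem{Cr} P. Cromwell, {\it Embedding knots and links in an open book I: Basic properties}, Topology Appl. {\bf 64} (1995), 37--58.

\bibitem{DET} J. Dalton, J. Etnyre and L. Traynor, {\it Legendrian torus and cable links}, arXiv:2107.12323.

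\bibitem{DP} I. Dynnikov and M. Prasolov, {\it Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. (2013), 97--144.

\bibitem{El} Y. Eliashberg, {\it Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier {\bf 42} (1992), 165--192.

\bibitem{EH1} J. Etnyre and K. Honda, {\it Knots and contact geometry I: Torus knots and the figure eight knot}, J. Symplectic Geom. {\bf 1} (2001), 63--120.

\bibitem{EH2} J. Etnyre and K. Honda, {\it On connected sums and Legendrian knots}, Adv. Math. {\bf 179} (2003), 59--74.

\bibitem{ENV} J. Etnyre, L. Ng and V. V\'ertesi, {\it Legendrian and transverse twist knots}, J. Eur. Math. Soc. {\bf 15} (2013), 969--995.

\bibitem{Gi} E. Giroux, {\it Convexit\'e en topologie de contact}, Comment. Math. Helv. {\bf 66} (1991), 637--677.

\bibitem{Ho} K. Honda, {\it On the classification of tight contact structures I}, Geom. Topol. {\bf 4} (2000), 309--368.

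\bibitem{Kal} T. K\'alm\'an, {\it Maximal Thurston--Bennequin number of $+$adequate links}, Proc. Amer. Math. Soc. {\bf 136} (2008), 2969--2977.

\bibitem{Kar} R. Karp, {\it Reducibility among combinatorial problems}, Complexity of Computer Computations, Plenum, 1972, 85--103.

\bibitem{KT} D. Koenig and A. Tsvietkova, {\it NP-hard problems naturally arising in knot theory}, Trans. Amer. Math. Soc. Ser. B {\bf 8} (2021), 420--441.

\bibitem{La} M. Lackenby, {\it The efficient certification of knottedness and Thurston norm}, Adv. Math. {\bf 387} (2021), 107796.

\bibitem{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, {\it The unbearable hardness of unknotting}, Adv. Math. {\bf 381} (2021), 107648.

\bibitem{MSS} A. de Mesmay, M. Schaefer and E. Sedgwick, {\it Link crossing number is NP-hard}, J. Knot Theory Ramifications {\bf 29} (2020), 2050043.

\bibitem{Mo} K. Mohnke, {\it Legendrian links of topological unknots}, Contemp. Math. {\bf 279} (2001), 209--211.

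\bibitem{Ng} L. Ng, {\it A Legendrian Thurston--Bennequin bound from Khovanov homology}, Algebr. Geom. Topol. {\bf 5} (2005), 1637--1653.

\bibitem{NT} L. Ng and D. Thurston, {\it Grid diagrams, braids, and contact geometry}, Proceedings of G\"okova Geometry-Topology Conference 2008, International Press, 2009, 120--136.

\bibitem{Rud} L. Rudolph, {\it An obstruction to sliceness via contact geometry and ``classical'' gauge theory}, Invent. Math. {\bf 119} (1995), 155--163.

\bibitem{Rut} D. Rutherford, {\it The Thurston--Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond}, Int. Math. Res. Not. (2006), Art. ID 78591.

\bibitem{To} I. Torisu, {\it On the additivity of the Thurston--Bennequin invariant of Legendrian knots}, arXiv:math/0103023.

\end{thebibliography}

\end{document}
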